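\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amssymb,a4wide,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cX}{\mathcal X}
\newcommand{\cW}{\mathcal W_N^+}
\newcommand{\De}{\mathrm d}
\newcommand{\w}{\mathrm w}
\newcommand{\ah}{\overline a}
\newcommand{\capa}{\mathrm{cap}_\alpha}
\newcommand{\trho}{\widetilde\rho}

\begin{document}

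\title[Hard wall repulsion for non-convex gradient interfaces]{Hard wall repulsion for gradient interfaces with non-convex potentials on $\Z^d$, $d\geq3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study gradient interfaces on $\Z^d$, $d\ge3$, whose Boltzmann weight is a mixture of centered Gaussians. This class contains the non-convex model of Biskup and Koteck\'y, the potentials $|s|^\alpha$ with $0<\alpha\le2$, and potentials of logarithmic growth. We find the exact exponential rate of the probability that the interface is non-negative on the $N$-blow-up of a Lipschitz domain, together with the height and the limit shape of the conditioned interface. If the potential grows like a power, the interface rises to an explicit polylogarithmic height and the rate is a homogenized capacity. This holds for the free state whether or not phases coexist. If the potential grows logarithmically and phases do not coexist, the height is a power of $N$, and the shape solves a singular Lane--Emden equation. The proofs combine the monotonicity of the associated random conductances with Talagrand's transport inequality and a resampling of the even and odd sites.
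\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the repulsion that a hard wall exerts on a random interface whose interaction is \emph{neither Gaussian nor convex}. An interface that must stay above a substrate moves away from it to make room for its own fluctuations. Early rigorous results on this entropic repulsion are in \cite{BEF,LM}. For the discrete Gaussian free field (GFF) on $\Z^d$, $d\geq3$, it was shown in \cite{BDZ} that positivity on a region of diameter $N$ has a cost of order $N^{d-2}\log N$, with a constant given by a capacity, and that the field is lifted to a flat plateau at a height of order $\sqrt{\log N}$. The pathwise description is in \cite{DG99}. Sharp asymptotics are now also known for the GFF among quenched uniformly elliptic conductances \cite{CP}, for a large class of stationary Gaussian fields \cite{FFM}, and for walls placed near the repulsion height \cite{LS}. All these results concern Gaussian fields. For uniformly convex potentials, \cite{DG00} gives the correct orders of magnitude, with constants that do not match.

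Without convexity the heights need not satisfy the FKG inequality, and the Brascamp--Lieb inequality is not directly available. Moreover, several phases can coexist, as shown in \cite{BK} for $d=2$. The model of \cite{BK} is a mixture of Gaussian free fields with random conductances, and such mixtures have become a standard class of non-convex models. Their fluctuations and scaling limits are studied in \cite{BS,BrS,Ye,AW} and their phase diagram in \cite{Bu}; see \cite{BCS} for recent scaling limits for non-convex potentials. Chiarini and Pasqui \cite{CP} raise the problem of understanding extremes and hard wall repulsion for these models. We know of no earlier sharp result on it.

We solve the hard wall problem at leading order, for the free state of the model, and without asking that the conductances be bounded above or below. It turns out that the Gaussian picture is not universal. It persists for potentials that grow like a power, at a height which depends on the potential. For potentials of logarithmic growth the interface rises to a polynomial height, it is not flat above the wall, and the rate is not a capacity.
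\vspace{\baselineskip}

Let us define the model. Throughout, $d\geq3$ and the potential $U:\R\to[0,\infty)$ satisfies
\begin{equation}\label{eq:mix}
e^{-U(s)}=\int_{(0,\infty)}e^{-\omega s^2/2}\rho(\De\omega),\qquad \int_\R s^2e^{-U(s)}\De s<\infty,
\end{equation}
for a probability measure $\rho$. Thus $U$ is even, continuous and strictly increasing on $[0,\infty)$. The interface has the formal law
\begin{equation}\label{eq:formal}
\exp\Big\{-\sum_eU(\nabla_e\varphi)\Big\}\prod_{x\in\Z^d}\De\varphi_x,
\end{equation}
where $e$ runs over the nearest-neighbor edges. The finite-volume measures with free and with zero boundary conditions converge to translation invariant Gibbs measures $\bbP$ and $\bbP^\w$, see Proposition~\ref{prop:states}. In the free case the gradients converge, and the heights are fixed by asking that their spatial average vanish. We write $\bbE$ for the expectation under $\bbP$. The measure $\bbP$ is obtained by sampling conductances $\omega$ from a dependent law $\bbQ$, and then the GFF with conductances $\omega$. Its \emph{stiffness} $\ah\in(0,\infty)$ is the homogenized conductance of $\bbQ$, see \eqref{eq:ah}. We will show that
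\begin{equation}\label{eq:crit}
\bbP=\bbP^\w\quad\text{whenever $sU'(s)$ is strictly increasing on $(0,\infty)$.}
\end{equation}

We consider two kinds of growth.
\begin{itemize}
\item[(P)] $U$ is regularly varying at infinity with index $\alpha\in(0,2]$.
\item[(L)] $e^{-U}$ is regularly varying at infinity with index $-b$ for some $b>3$, and $\bbP=\bbP^\w$.
\end{itemize}
To each we attach a height $h_N$ and a function $\Theta:\R\to[0,\infty]$. In case (P), let $\capa$ be the infimum of $\sum_e|\nabla_eu|^\alpha$ over finitely supported $u:\Z^d\to\R$ with $u(0)=1$, and set
\begin{equation}\label{eq:hP}
\capa\,U(h_N)=2\log N,\qquad \Theta(s)=\begin{cases}0,&s\geq1,\\ \infty,&s<1.\end{cases}
\end{equation}
In case (L), let $m=2db-1$ and
\begin{equation}\label{eq:Psi}
Z_x(\varphi)=\int_\R\prod_{y\sim x}e^{-U(s-\varphi_y)}\De s,\qquad\gamma=\bbE[1/Z_0],\qquad\Psi(t)=\gamma\int_t^\infty e^{-2dU(s)}\De s.
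\end{equation}
We will see that $\gamma<\infty$ and $\bbP[\varphi_0>t]\sim\Psi(t)$. In this case we set
\begin{equation}\label{eq:hL}
N^2\Psi(h_N)=h_N^2,\qquad\Theta(s)=\begin{cases}s^{-m},&s>0,\\ \infty,&s\le0.\end{cases}
\end{equation}

Let $V\subseteq\R^d$ be a bounded Lipschitz domain, $V_N=(NV)\cap\Z^d$, and let
\[
\cW=\{\varphi_x\geq0\text{ for all }x\in V_N\}
\]
be the hard wall event. On the homogeneous Sobolev space $\dot H^1(\R^d)$, the functional
\begin{equation}\label{eq:I}
\cI(f)=\frac{\ah}2\int_{\R^d}|\nabla f|^2\De z+\int_V\Theta(f)\,\De z
\end{equation}
has a unique minimizer $f_V$, which is continuous. Our main result is the following.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:mix} and either \textup{(P)} or \textup{(L)}. Then
\begin{itemize}
\item[i)]
\[
\lim_{N\to\infty}\frac1{N^{d-2}h_N^2}\log\bbP[\cW]=-\cI(f_V),
\]
\item[ii)] for all $\varepsilon,R>0$, in probability under $\bbP[\,\cdot\,|\cW]$,
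\[
\frac1{N^d}\,\#\Big\{x\in\Z^d:\ |x|\le RN,\ \Big|\frac{\varphi_x}{h_N}-f_V(x/N)\Big|>\varepsilon\Big\}\longrightarrow0,
\]
\item[iii)] if $\bbP=\bbP^\w$, then for every bounded Lipschitz function $A$ of finitely many gradients, in probability under $\bbP[\,\cdot\,|\cW]$,
\[
\frac1{|V_N|}\sum_{x\in V_N}A(\varphi_{x+\cdot})\longrightarrow\bbE[A].
\]
\end{itemize}
\end{theorem}

In case (P), $f_V$ is the harmonic potential of $V$ and $\cI(f_V)=\frac12\ah\,\mathrm{Cap}(V)$, where $\mathrm{Cap}(V)=\int|\nabla f_V|^2$. The models of \cite{BK,BS} have $\lambda=\min\operatorname{supp}\rho>0$, so that $U(s)\sim\lambda s^2/2$. Writing $g$ for the Green function with unit conductances, we obtain
\[
h_N\sim\sqrt{\frac{4g(0,0)}\lambda\log N},\qquad\log\bbP[\cW]\sim-\frac{2g(0,0)}\lambda\,\ah\,\mathrm{Cap}(V)\,N^{d-2}\log N .
\]
This is the annealed counterpart of the formula of \cite{CP}. The potentials $\beta|s|^\alpha$ and $\beta((1+s^2)^{\alpha/2}-1)$ are Bernstein functions of $s^2$, so they satisfy \eqref{eq:mix}, and \eqref{eq:crit} applies to them for every $\beta>0$. For $\alpha\leq1$ one has $\capa=2d$, because $2d$ disjoint half-lines leave the origin. Hence
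\[
h_N\sim\Big(\frac{\log N}{d\beta}\Big)^{1/\alpha}.
\]
The potential $\beta|s|$ is the continuous solid-on-solid model, for which the cost is of order $N^{d-2}(\log N)^2$.

The basic example in case (L) is $U(s)=\beta\log(1+s^2)$ with $\beta>3/2$, for which $\rho$ is a Gamma law and \eqref{eq:crit} applies again. Here $m=4d\beta-1$ and
\[
h_N\sim(\gamma N^2/m)^{1/(4d\beta+1)}.
\]
The limit shape in case (L) solves the singular Lane--Emden equation
\begin{equation}\label{eq:LE}
-\ah\,\Delta f=m\,f^{-m-1}\mathbf 1_V\quad\text{in }\R^d,\qquad f>0,\qquad\lim_{|z|\to\infty}f(z)=0;
\end{equation}
see \cite{CRT} for equations of this type. In particular it is strictly superharmonic in $V$. The reason is that the wall acts by removing isolated downward spikes. When these have a polynomial tail, raising the interface by a constant factor reduces their number only by a constant factor. The cost of removing them is then comparable to the elastic energy, and the two compete at every point of $V$. A competition of the same kind is found in \cite{LS} for the GFF when the wall is tuned to a narrow window of levels. Here it occurs without tuning and determines the leading order of the height.
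\vspace{\baselineskip}

A few words on the proofs. The main difficulty, compared with \cite{CP}, is that the conditioning changes the conductances. One cannot use an almost sure homogenization theorem, and linear averages of the field are useless because a single very weakly attached site can dominate them. We work instead with arbitrary measures whose relative entropy with respect to $\bbP$ is $O(N^{d-2}h_N^2)$. Given the conductances, Talagrand's inequality \cite{Ta} writes the field as a GFF plus a function of controlled energy. We then show that for \emph{bounded} functions this energy is at least the homogenized one, except on an event of surface-order cost. In case (L) the elastic cost and the cost of the spikes have to be added with their exact constants. We achieve this, in both directions, by resampling the even sites and then the odd sites and using the chain rule for the entropy.

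The monotonicity of the conductances on which we rely was found by Buchholz \cite{Bu} for two-valued conductances. Comparison of Gaussian mixtures with independent conductances is also used in \cite{Se}. From homogenization theory we borrow the dual subadditive quantity of \cite{AKM}, and the idea of treating clusters of large conductances as single sites, as in \cite{BD}.

Section~\ref{sec:not} collects notation and the tools we need. Section~\ref{sec:ent} describes measures of moderate entropy, and Section~\ref{sec:tail} treats the tail of the field at one site. Part i) of Theorem~\ref{thm:main} is proved in Section~\ref{sec:wall}. Parts ii) and iii) are proved in Section~\ref{sec:rep}, which ends with the order of the maximum and with the cases we leave open. The appendices contain the construction of the infinite-volume measures and the homogenization lemma.

The letters $c,C$ stand for positive constants that may vary between occurrences. They may depend on $d$, $U$, $V$ and on auxiliary parameters already fixed, but never on $N$ or on the height $t$.

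\section{Notation and auxiliary results}\label{sec:not}

We write $B(x,r)$ for the closed $\ell^\infty$-ball in $\Z^d$, $\partial\Lambda$ for the outer boundary of $\Lambda$, and $\cF_\Lambda=\sigma(\varphi_x:x\in\Lambda)$. A site is even or odd according to the sum of its coordinates. For $e=\{x,x+e_i\}$ we set $\nabla_eu=u(x+e_i)-u(x)$, and $p_e=p_i$ for $p\in\R^d$. We write $\nu[X]$ for the integral of $X$ against a measure $\nu$, and abbreviate
\[
v_N=N^{d-2}h_N^2 .
\]
In case (P), $h_N$ is at most a power of $\log N$. In case (L), $\Psi$ is regularly varying with index $-m$, so $h_N=N^{2/(m+2)+o(1)}$; see \cite{BGT} for regular variation. In both cases
\begin{equation}\label{eq:scales}
h_N\to\infty,\qquad v_N=o(N^{d-1}).
\end{equation}

\subsection{Entropy}
The relative entropy satisfies, for $X\geq0$ and any event $E$,
\begin{equation}\label{eq:ent}
\nu[X]\le H(\nu|\bbP)+\log\bbE[e^X],\qquad\nu[E]\le\frac{H(\nu|\bbP)+\log2}{-\log\bbP[E]}.
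\end{equation}
Also $H(\nu|\bbP)\geq-\log\bbP[E]$ if $\nu[E]=1$, with equality for $\nu=\bbP[\,\cdot\,|E]$. For finite $\Lambda$, let $\nu^\Lambda$ be obtained from $\nu$ by resampling the field in $\Lambda$ according to $\bbP[\,\cdot\,|\cF_{\Lambda^c}]$. Let $\nu^{\Lambda,E}$ be obtained in the same way, with the resampling conditioned on $E$. The chain rule gives
\begin{align}
H(\nu|\bbP)&\geq H(\nu^\Lambda|\bbP)+\nu\big[-\log\bbP[E|\cF_{\Lambda^c}]\big]\qquad\text{if }\nu[E]=1,\label{eq:chain1}\\
H(\nu^{\Lambda,E}|\bbP)&\le H(\nu|\bbP)+\nu\big[-\log\bbP[E|\cF_{\Lambda^c}]\big].\label{eq:chain2}
\end{align}

\subsection{Gaussian free fields}
For positive conductances $\omega$ let $\cE^\omega(u)=\sum_e\omega_e(\nabla_eu)^2$. If the network is transient, we denote by $g^\omega$ its Green function and by $\bbP^\omega$ the centered Gaussian law with covariance $g^\omega$. Its Cameron--Martin space $\cD^\omega$ is the completion of the finitely supported functions under $\cE^\omega$. Composition with a $1$-Lipschitz function vanishing at $0$ preserves $\cD^\omega$ and does not increase the energy. If $\theta$ is a unit flow from $x$ to infinity with $\sum_e\theta_e^2/\omega_e<\infty$, then the network is transient and
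\begin{equation}\label{eq:flow}
u(x)=-\sum_e\theta_e\nabla_eu\quad(u\in\cD^\omega),\qquad g^\omega(x,x)\le\sum_e\theta_e^2/\omega_e;
\end{equation}
see \cite[Chapters 2 and 9]{LP}. We write $\theta^x$ for the unit current flow from $x$ for unit conductances, so that $\sum_e\theta^x_e\theta^y_e=g(x,y)$.

The Cameron--Martin formula and Jensen's inequality give $\bbP^\omega[F+S]\geq e^{-\cE^\omega(F)/2}\bbP^\omega[S]$ for symmetric $S$. Together with \v Sid\'ak's inequality \cite{Si}, this shows that if $F\in\cD^\omega$ and $F\geq t>0$ on $V_N$, then
\begin{equation}\label{eq:sidak}
\bbP^\omega[\cW]\geq e^{-\cE^\omega(F)/2}\prod_{x\in V_N}\bbP^\omega[|\varphi_x|\le t].
\end{equation}
Talagrand's inequality \cite{Ta} states that any $\nu$ of finite entropy admits a coupling of $\varphi\sim\nu$ and $\varphi'\sim\bbP^\omega$ with $\varphi-\varphi'\in\cD^\omega$ and
\begin{equation}\label{eq:T2}
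E\big[\cE^\omega(\varphi-\varphi')\big]\le2H(\nu|\bbP^\omega).
\end{equation}
One can use the successive quantile coupling of the coordinates in an orthonormal basis of $\cD^\omega$, which is measurable in $(\omega,\nu)$.

\subsection{The law of the conductances}
Let $\trho$ be the probability measure proportional to $\omega^{-1/2}\rho(\De\omega)$. If $\omega\sim\trho$ and $G$ is an independent standard Gaussian, then $\eta=G/\sqrt\omega$ has density proportional to $e^{-U}$. Thus
\begin{equation}\label{eq:mom}
\trho[\omega^{-k}]=E|\eta|^{2k}/E|G|^{2k}\quad(k>0),\qquad\text{and in particular}\quad\trho[\omega^{-1}]<\infty.
\end{equation}

On a finite graph $\Gamma$, with loops and multiple edges allowed, consider the measure proportional to $\prod_ee^{-\omega_e(\nabla_e\varphi)^2/2}\rho(\De\omega_e)\,\De\varphi$, with one vertex of each component pinned at $0$. Its $\varphi$-marginal is the gradient model on $\Gamma$. By the matrix-tree theorem its $\omega$-marginal is
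\[
\bbQ_\Gamma(\De\omega)\propto T_\Gamma(\omega)^{-1/2}\prod_e\rho(\De\omega_e),
\]
where $T_\Gamma$ is the product of the spanning tree polynomials of the components. We write $\preceq$ for stochastic domination.

\begin{lemma}\label{lem:mono}
$\bbQ_\Gamma$ satisfies the FKG inequality. If $\Gamma'$ is obtained from $\Gamma$ by identifying vertices, then $\bbQ_\Gamma\preceq\bbQ_{\Gamma'}$. In particular $\trho^{\,\otimes}\preceq\bbQ_\Gamma\preceq\rho^\otimes$.
\end{lemma}
\begin{proof}
By Kirchhoff's formula, $\partial_{\omega_e}\log T_\Gamma$ is the effective resistance between the endpoints of $e$. By Rayleigh's principle it does not increase when conductances are raised or vertices are identified. Hence $T_\Gamma^{-1/2}$ is log-supermodular, which implies the FKG inequality \cite{KR}, and $\De\bbQ_{\Gamma'}/\De\bbQ_\Gamma$ is increasing, which then implies the domination. Finally, a disjoint union of edges gives $\trho^{\,\otimes}$, and a single vertex with loops gives $\rho^\otimes$.
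\end{proof}

For a cube $\Lambda\subseteq\Z^d$, let $\bbQ_\Lambda$ correspond to the induced graph, and $\bbQ_\Lambda^\w$ to the graph in which $\Lambda^c$ is contracted to a point. These are the free and the zero boundary conditions. We extend them to the remaining edges by independent conductances, of law $\trho$ and $\rho$ respectively. By Lemma~\ref{lem:mono}, $\bbQ_\Lambda$ increases and $\bbQ^\w_\Lambda$ decreases with $\Lambda$. Their limits are invariant under translations and lattice symmetries, and
\begin{equation}\label{eq:dom}
\trho^{\,\otimes}\preceq\bbQ\preceq\bbQ^\w\preceq\rho^\otimes .
\end{equation}
Similarly, for any family of disjoint cubes $\square$,
\begin{equation}\label{eq:block}
\bbQ\succeq\bigotimes_\square\bbQ_\square\otimes\bigotimes_{\text{other edges}}\trho .
\end{equation}
By \eqref{eq:flow}, \eqref{eq:mom} and \eqref{eq:dom}, $g^\omega(0,0)$ is integrable under $\bbQ$ and $\bbQ^\w$. We define $\bbP=\bbQ(\De\omega)\bbP^\omega(\De\varphi)$ and $\bbP^\w=\bbQ^\w(\De\omega)\bbP^\omega(\De\varphi)$, and use the same symbols for the $\varphi$-marginals. The next statement is proved in Appendix~\ref{app:states}.

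\begin{prop}\label{prop:states}
As $\Lambda\to\Z^d$, the joint law of the conductances, the effective resistances across edges and the gradients converges to that under $\bbP$ for free boundary conditions, and to that under $\bbP^\w$ for zero boundary conditions. Both $\bbP$ and $\bbP^\w$ are Gibbs measures for \eqref{eq:formal}. The law $\bbQ$ is mixing, and \eqref{eq:crit} holds.
\end{prop}

\subsection{Homogenization}
Let $\cH$ be the Hilbert space of translation covariant fields $\zeta=(\zeta_e(\omega))_e$ with
$\|\zeta\|^2=\sum_{i=1}^d\bbQ[\omega_{0,e_i}\zeta_{0,e_i}^2]<\infty$.
By \eqref{eq:mom} and \eqref{eq:dom}, $\cH$ embeds continuously into $L^1(\bbQ)$. By lattice symmetry there is $\ah$ such that, for all $p\in\R^d$,
\begin{equation}\label{eq:ah}
\ah\,|p|^2=\min\big\{\|\zeta\|^2:\ \zeta\in\cH\text{ is a.s.\ a gradient, and }\bbQ[\zeta_e]=p_e\text{ for all }e\big\}.
\end{equation}
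For a cube $\square$ and a function $q$ on its edges, let
\begin{equation}\label{eq:J}
J_\square(q)=\sup_u\sum_{e\subseteq\square}\Big(q_e\nabla_eu-\frac12\omega_e(\nabla_eu)^2\Big)\le\sum_{e\subseteq\square}\frac{q_e^2}{2\omega_e}.
\end{equation}
This is a non-negative quadratic form in $q$, and it is decreasing in $\omega$. Let $\square_\ell=[0,\ell)^d\cap\Z^d$. Since the conductances need not be integrable, we prove the following lemma in Appendix~\ref{app:hom}.

\begin{lemma}\label{lem:hom}
One has $0<\ah<\infty$, and the following hold.
\begin{itemize}
\item[a)] $\limsup_{\ell\to\infty}\ell^{-d}\,\bbQ_{\square_\ell}[J_{\square_\ell}(p)]\le1/(2\ah)$, uniformly over unit vectors $p\in\R^d$.
\item[b)] For $f\in C_c^\infty(\R^d)$ and $\varepsilon>0$ there are finitely supported functions $F_N$, depending on $\omega$, with
\[
\limsup_{N\to\infty}N^{2-d}\,\bbQ[\cE^\omega(F_N)]\le(\ah+\varepsilon)\int|\nabla f|^2
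\]
and $\bbQ[\cG_N]\to1$, where $\cG_N=\{|F_N(x)-f(x/N)|\le(\log N)^2/N\text{ for all }x\in B(0,N^2)\}$.
\end{itemize}
\end{lemma}

\subsection{The variational problem}
The functional $\cI$ is coercive, lower semicontinuous and strictly convex, so it has a unique minimizer $f_V$. In case (P) this is the harmonic potential of $V$, and $V$ and $\overline V$ have the same capacity because $V$ is Lipschitz. In case (L), $f_V$ is superharmonic because $\Theta$ is non-increasing. As $f_V\neq0$, it is bounded below on $V$ by a positive constant. We may therefore differentiate $\cI$ at $f_V$, which gives \eqref{eq:LE} with a bounded right-hand side. So $f_V$ is $C^1$, and it can be approximated by test functions both in $\dot H^1$ and uniformly on $\overline V$. In conclusion,
\begin{equation}\label{eq:smooth}
\cI(f_V)=\inf\big\{\cI(f):f\in C_c^\infty(\R^d),\ \textstyle\min_{\overline V}f>s_0\big\},
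\end{equation}
where $s_0=1$ in case (P) and $s_0=0$ in case (L).

\section{Preliminary estimates for measures of moderate entropy}\label{sec:ent}

In this section we describe the measures whose entropy relative to $\bbP$ is $O(v_N)$, first on the macroscopic scale and then on the lattice scale. Only \eqref{eq:mix} and \eqref{eq:scales} are used.

\subsection{The macroscopic profile}
For $w\in C_c^\infty(\R^d)$ let $\psi$ be the solution of $-\Delta\psi=w$ vanishing at infinity, and let $\|w\|_{-1}^2=\int|\nabla\psi|^2$.

\begin{lemma}\label{lem:surface}
Let $w\in C_c^\infty(\R^d)$ and $M,R,\varepsilon>0$. For large $N$, outside an event of $\bbQ$-probability at most $e^{-cN^{d-1}}$, every $u\in\cD^\omega$ with $|u|\le M$ satisfies
\begin{align}
\int w(z)\,u(\lfloor Nz\rfloor)\,\De z&\le\frac{\cE^\omega(u)}{2N^{d-2}}+\frac{\|w\|_{-1}^2}{2\ah}+\varepsilon,\label{eq:dual}\\
N^{1-d}\sum_{e\subseteq B(0,RN)}|\nabla_eu|&\le\frac{\cE^\omega(u)}{2N^{d-2}}+C.\label{eq:BV}
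\end{align}
\end{lemma}
\begin{proof}
For $e=\{x,x+e_i\}$, let $q_e$ be $N^{d-2}$ times the integral of $\partial_i\psi$ over the common face of the cells $(x+[0,1]^d)/N$ and $(x+e_i+[0,1]^d)/N$. Then
\begin{equation}\label{eq:q}
|q_e|\le\frac CN\Big(1+\frac{|x|}N\Big)^{1-d},\qquad\Big|q_e-\frac1N\partial_i\psi\Big(\frac xN\Big)\Big|\le\frac C{N^2}\Big(1+\frac{|x|}N\Big)^{-d}.
\end{equation}
In particular $\sum_eq_e^2/\omega_e<\infty$ almost surely. The divergence theorem gives
\[
N^{d-2}\int w(z)\,u(\lfloor Nz\rfloor)\,\De z=\sum_eq_e\nabla_eu
\]
for finitely supported $u$, and hence for all $u\in\cD^\omega$.

Partition $\Z^d$ into cubes of side $\ell$. Since $|u|\le M$,
\[
\sum_eq_e\nabla_eu-\frac12\cE^\omega(u)\le X:=\sum_\square\Big(J_\square(q)\wedge\frac{CM\ell^d}N\Big)+\sum_{\text{other edges}}\Big(\frac{q_e^2}{2\omega_e}\wedge\frac{CM}N\Big).
\]
The variable $X$ is decreasing in $\omega$, so we may estimate its upper tail under the product measure in \eqref{eq:block}. The second sum has mean at most $CN^{d-2}/\ell$ for large $N$, with $C$ independent of $\ell$. In the first sum, compare $q$ on each cube with the constant vector $N^{-1}\nabla\psi(x_\square/N)$, where $x_\square\in\square$. By \eqref{eq:q} the squared differences sum to $O(\ell^2N^{d-4})$. Since $\sqrt{J_\square}$ is a seminorm, \eqref{eq:J} and Lemma~\ref{lem:hom}, a), show that, for $\ell$ and then $N$ large,
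\[
E[X]\le N^{d-2}\Big(\frac{\|w\|_{-1}^2}{2\ah}+\frac\varepsilon2\Big).
\]
The terms of $X$ are independent and lie in $[0,C/N]$. Hence $\log E[e^{\delta NX}]\le\delta N(1+C\delta)E[X]$ for small $\delta>0$, and Chebyshev's inequality proves \eqref{eq:dual}.

For \eqref{eq:BV}, apply the same argument to the bound
\[
\frac{|\nabla_eu|}N-\frac12\omega_e(\nabla_eu)^2\le\frac1{2N^2\omega_e}\wedge\frac{2M}N,
\]
summed over the edges of $B(0,RN)$.
\end{proof}

Let $\cX$ be the Polish space of measurable functions $\R^d\to[-\infty,\infty]$, with the distance $\int|\arctan f-\arctan f'|\,e^{-|z|}\De z$. We set $\varphi^N(z)=\varphi_{\lfloor Nz\rfloor}/h_N$.

\begin{prop}\label{prop:macro}
Suppose that $H(\nu_N|\bbP)=O(v_N)$. Then the laws of $\varphi^N$ under $\nu_N$ are tight in $\cX$. If they converge along a subsequence to the law of $f$, then $f\in\dot H^1(\R^d)$ almost surely and, along that subsequence,
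\[
\liminf_{N}\frac{H(\nu_N|\bbP)}{v_N}\geq\frac{\ah}2\,E\int|\nabla f|^2 .
\]
\end{prop}
\begin{proof}
Write $h=h_N$ and $H_N=H(\nu_N|\bbP)$. Extend $\nu_N$ to pairs $(\omega,\varphi)$ by keeping the same density with respect to $\bbP$. By the chain rule and \eqref{eq:T2}, on a larger space we can write $\varphi=\varphi'+F'$, where $\varphi'$ has law $\bbP^\omega$ given $\omega$ and $E[\cE^\omega(F')]\le2H_N$.

\emph{Step 1: removing the very weak edges.} The law of $\omega$ is no longer $\bbQ$, so we have to show that $\varphi'$ is still negligible. Let
\[
a_e=\sum_xe^{-|x|/N}(\theta^x_e)^2,\qquad\omega_e^+=\omega_e\vee\frac{a_eh}{N^2},\qquad n=\#\{e:\omega_e^+\neq\omega_e\}.
\]
Then $\sum_ea_e\le CN^d$, and by Markov's inequality $\sum_e\trho[\omega<a_eh/N^2]\le CN^{d-2}h$. Using \eqref{eq:dom}, and $e^s\le1+2s$ on $[0,1]$, we get
\[
\log\bbQ[h^n]\le Cv_N,\qquad\log\bbQ\Big[\exp\Big\{\frac h{N^2}\sum_e\frac{a_e}{\omega_e^+}\Big\}\Big]\le CN^{d-2}h .
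\]
Therefore, by \eqref{eq:ent},
\begin{equation}\label{eq:weak}
\nu_N[n]\le\frac{Cv_N}{\log h},\qquad\nu_N\Big[\sum_e\frac{a_e}{\omega^+_e}\Big]\le CN^dh .
\end{equation}
On $\cD^\omega$, the form $\cE^{\omega^+}$ is represented by $I+K$, where $K\geq0$ has rank at most $n$. Given $\omega$, we can thus write $\varphi'=\varphi^++\xi$, where $\varphi^+\sim\bbP^{\omega^+}$ and $\xi$ is a Gaussian vector in $\cD^\omega$ with covariance operator $I-(I+K)^{-1}$. This operator has trace at most $n$. With $F=F'+\xi$ we have $\varphi=\varphi^++F$, and \eqref{eq:flow} and \eqref{eq:weak} give
\begin{equation}\label{eq:decomp}
E[\cE^\omega(F)]\le2H_N+o(v_N),\qquad N^{-d}\sum_xe^{-|x|/N}E\big[(\varphi_x^+/h)^2\big]\le C/h .
\end{equation}
So it suffices to prove the proposition with $F^N=F(\lfloor N\cdot\rfloor)/h$ in place of $\varphi^N$.

\emph{Step 2: passing to the limit.} Since $H_N=o(N^{d-1})$, the exceptional events of Lemma~\ref{lem:surface} have vanishing probability under $\nu_N$, by \eqref{eq:ent}. The variables $Y_N=\cE^\omega(F)/(2v_N)$ are tight. By \eqref{eq:BV}, the total variation of $\arctan F^N$ on each ball is tight. Since $BV$ embeds compactly in $L^1$ on balls, $F^N$ is tight in $\cX$.

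Take a further subsequence that realizes the lower limit and along which $(F^N,Y_N)$ converges in law to $(f,Y)$. By Fatou's lemma and \eqref{eq:decomp}, $E[Y]\le\liminf H_N/v_N$. Let $f_M$ be the truncation of $f$ to $[-M,M]$. Applying \eqref{eq:dual} to the truncation of $F/h$ gives, almost surely,
\[
\int wf_M\le Y+\frac{\|w\|_{-1}^2}{2\ah}.
\]
This holds simultaneously for all integers $M$ and a countable dense set of $w$, hence for all $w\in C_c^\infty$. By duality, $f_M\in\dot H^1$ and $\frac{\ah}2\int|\nabla f_M|^2\le Y$. By the Sobolev inequality $f$ is finite almost everywhere, and letting $M\to\infty$ concludes the proof.
\end{proof}

\subsection{Local statistics}

\begin{prop}\label{prop:local}
Assume $\bbP=\bbP^\w$ and $H(\nu_N|\bbP)=o(N^d)$. Let $A$ be a bounded Lipschitz function of finitely many gradients, and let $D\subseteq\R^d$ be bounded and open with $|\partial D|=0$. Then, in $\nu_N$-probability,
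\begin{equation}\label{eq:local}
N^{-d}\sum_{x\in D_N,\ x\text{ even}}A(\varphi_{x+\cdot})\longrightarrow\tfrac12|D|\,\bbE[A],
\end{equation}
and the same holds for odd sites.
\end{prop}
\begin{proof}
Call an event \emph{likely} if its complement has probability at most $e^{-cN^d}$ for large $N$. By \eqref{eq:ent}, it is enough to show that under $\bbP$ the two sides of \eqref{eq:local} are likely to differ by at most $C\varepsilon$, for every $\varepsilon>0$, with $C$ depending only on $A$ and $D$.

Fix an even $\ell$ and identify all the sites having a coordinate divisible by $\ell$. By Lemma~\ref{lem:mono} there is a coupling $\omega\le\omega'$ in which $\omega\sim\bbQ$, and $\omega'$ has independent laws $\bbQ_\square^\w$ in the cells of this grid. Given $\omega'$, let $\varphi'$ be the GFF with conductances $\omega'$ that vanishes on the grid. Its covariance is dominated by $g^\omega$ as a quadratic form. So we can realize $\bbP$ as the law of $\varphi=\varphi'+\xi$, where, given $(\omega,\omega')$, the field $\xi$ is centered Gaussian and independent of $\varphi'$. The field $\varphi'$ consists of independent zero boundary Gibbs samples. By Hoeffding's inequality and Proposition~\ref{prop:states}, if $\ell$ is large, its average is likely to be within $\varepsilon$ of the right-hand side of \eqref{eq:local}. It remains to prove that
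\begin{equation}\label{eq:xi}
\sum_{e\in S}\big(|\nabla_e\xi|\wedge1\big)\le4\varepsilon|S|
\end{equation}
is likely, where $S$ is the set of edges of $B(0,CN)$.

Choose $K$ with $\trho[\omega<1/K]<\varepsilon$. By \eqref{eq:dom}, it is likely that at most $\varepsilon|S|$ edges of $S$ have $\omega_e<1/K$. Let $R_e\geq R'_e$ be the conditional variances of $\nabla_e\varphi$ and $\nabla_e\varphi'$. Partition $\Z^d$ into cubes of side $\ell$. Then $R_e$ is at most the effective resistance across $e$ within its own cube, and always at most $1/\omega_e$. These bounds are decreasing in $\omega$. By \eqref{eq:block}, Hoeffding's inequality and Proposition~\ref{prop:states}, for large $\ell$ it is likely that
\[
\frac1{|S|}\sum_{e\in S}R_e\wedge K\le\bbQ[R_e\wedge K]+\varepsilon^2,\qquad\frac1{|S|}\sum_{e\in S}R'_e\wedge K\geq\bbQ^\w[R_e\wedge K]-\varepsilon^2 .
\]
The two expectations are equal by assumption. On this event, by the Cauchy--Schwarz inequality, the sum of $|\nabla_e\xi|$ over the edges of $S$ with $\omega_e\geq1/K$ has conditional mean at most $\sqrt2\,\varepsilon|S|$. This sum is $\sqrt{K|S|}$-Lipschitz for the norm $\sqrt{\cE^\omega}$, and the covariance of $\xi$ is dominated by $g^\omega$. By Gaussian concentration it is likely to be at most $3\varepsilon|S|$. This proves \eqref{eq:xi}.
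\end{proof}

\section{Tail of the field at one site}\label{sec:tail}

Here we identify the local fluctuations that the wall has to suppress.

\subsection{Potentials of power growth}

\begin{lemma}\label{lem:tailP}
In case \textup{(P)}, as $t\to\infty$,
\[
\bbQ\big[e^{-t^2/(2g^\omega(0,0))}\big]\le\exp\{-(1-o(1))\,\capa U(t)\}.
\]
\end{lemma}
\begin{proof}
The integrand is decreasing in $\omega$, so we may take $\omega\sim\trho^{\,\otimes}$. The function $u=g^\omega(\cdot,0)/g^\omega(0,0)$ has values in $[0,1]$, with $u(0)=1$ and $\cE^\omega(u)=1/g^\omega(0,0)$. Fix a small $\varepsilon>0$ and then a large $r$, and let $\overline u$ be the average of $u$ on $B(0,r)$.

Suppose first that $\overline u\geq\varepsilon$. Let $\overline\theta$ be the average of the flows $\theta^x$, $x\in B(0,r)$, so that $\sum_e\overline\theta_e^2\le Cr^{2-d}$. By \eqref{eq:flow}, $\cE^\omega(u)\geq\varepsilon^2/Y$ with $Y=\sum_e\overline\theta_e^2/\omega_e$. Using $e^{-s}\le k!\,s^{-k}$, Minkowski's inequality, \eqref{eq:mom} and $k!\le E|G|^{2k}$, we obtain
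\[
E\big[e^{-\varepsilon^2t^2/(2Y)}\big]\le(Cr^{2-d}\varepsilon^{-2})^k\,E\big[(\eta/t)^{2k}\big].
\]
Take $k=\lceil U(t)\rceil$. For large $t$ we have $t\le e^k$, and Potter's bounds give $U(ts)\geq ks^{\alpha/2}/3$ for $s\geq1$. Hence
\[
E\big[(\eta/t)^{2k}\big]\le1+Ct\int_1^\infty\big(s^2e^{-s^{\alpha/2}/3}\big)^k\De s\le C^k .
\]
These constants do not depend on $r$. For $r$ large, this case therefore contributes at most $e^{-\capa U(t)}$.

Suppose now that $\overline u<\varepsilon$. We claim that, for $r$ large,
\begin{equation}\label{eq:loccap}
\sum_{e\subseteq B(0,r)}|\nabla_eu|^\alpha\geq(1-2\varepsilon)^\alpha\capa .
\end{equation}
We may assume that the sum is at most $\capa$. Since $|\nabla_eu|^2\le|\nabla_eu|^\alpha$, the Sobolev--Poincar\'e inequality gives $\sum_{B(0,r)}|u-\overline u|^{2d/(d-2)}\le C$, uniformly in $r$. So at most $C\varepsilon^{-2d/(d-2)}$ sites of the ball have $u>2\varepsilon$. If $r$ exceeds this number, the component of $0$ in $\{u>2\varepsilon\}$ lies in $B(0,r-1)$. The function equal to $(u-2\varepsilon)/(1-2\varepsilon)$ on this component and to $0$ elsewhere is then admissible for $\capa$, which proves \eqref{eq:loccap}.

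Round the numbers $|\nabla_eu|$, $e\subseteq B(0,r)$, down to a fine enough grid. The result is one of finitely many deterministic vectors $(s_e)$ with $\sum_es_e^\alpha\geq(1-3\varepsilon)^\alpha\capa$. Hence this case contributes at most
\[
\sum_{(s_e)}\prod_e\trho\big[e^{-\omega(ts_e)^2/2}\big].
\]
All negative moments of $\rho$ are finite in case (P), so H\"older's inequality gives $\trho[e^{-\omega t^2/2}]\le e^{-(1-o(1))U(t)}$. By regular variation the last display is at most $\exp\{-((1-3\varepsilon)^\alpha-o(1))\capa U(t)\}$. Let $\varepsilon\to0$.
\end{proof}

\begin{lemma}\label{lem:box}
In case \textup{(P)}, for every $\varepsilon\in(0,1)$ there are $r\in\mathbb N$ and $\delta,c>0$ such that the following holds for large $t$ and all $s\in\R$. If $|\varphi_y-s|\le\delta t$ for all $y\in\partial B(0,r)$, then
\[
\bbP\big[\varphi_0<s-(1-\varepsilon)t\,\big|\,\cF_{B(0,r)^c}\big]\geq\exp\{-(1-c)\,\capa U(t)\}.
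\]
\end{lemma}
\begin{proof}
Choose $r$, a function $u$ supported in $B(0,r)$ with $u(0)=1$, and $\delta>0$ such that $\sum_es_e^\alpha<\capa$. Here $s_e=(1-\varepsilon)|\nabla_eu|+2\delta$, and the sum is over the edges meeting $B(0,r)$. The configurations with $s-(1-\varepsilon)tu(y)-\varphi_y\in(0,1)$ for all $y\in B(0,r)$ belong to the event, have Lebesgue measure one, and satisfy $|\nabla_e\varphi|\le ts_e$. Keeping only the edges of a spanning forest rooted at the boundary shows that the partition function is at most $(\int e^{-U})^{|B(0,r)|}$. So the probability is at least $c\exp\{-\sum_eU(ts_e)\}$, and regular variation gives the claim.
\end{proof}

\subsection{Potentials of logarithmic growth}

We first show that large values occur at isolated sites.

\begin{lemma}\label{lem:pair}
In case \textup{(L)}, $\gamma<\infty$, and $\bbP[|\varphi_0|\geq t,\,|\varphi_{e_1}|\geq t]\le Ct^{-m-c}$ for $t\geq1$.
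\end{lemma}
\begin{proof}
Let $E_n$ and $E_n'$ be the expectations for the free models on $B(0,n)$ and on $B(0,n)\setminus\{0\}$. Integrating out $\varphi_0$ gives $E_n[1/Z_0]=1/E'_n[Z_0]$. By Lemma~\ref{lem:mono}, each gradient has second moment at most $\trho[\omega^{-1}]$ under $E'_n$. The neighbors of $0$ are joined by paths of bounded length avoiding $0$, and $Z_0$ is a positive continuous function of their differences. Hence $E'_n[Z_0]\geq c$, and $\gamma<\infty$ by Fatou's lemma.

Consider the $2d-1$ disjoint sets
\[
\{x:-x_1>\max_{j\neq1}|x_j|\},\qquad\{x:x_1\le0,\ \pm x_i>\max_{j\neq i}|x_j|\},\quad2\le i\le d .
\]
Each is connected and contains a neighbor of $0$. Each also contains a solid cone, and so it is transient for unit conductances. Together with their reflections in $\{x_1=1/2\}$, they provide $4d-2$ square-summable unit flows with disjoint supports, each starting from $0$ or from $e_1$. If $Y_j$ is the energy $\sum_e\theta_e^2/\omega_e$ of the $j$-th flow, then $g^\omega(0,0)\wedge g^\omega(e_1,e_1)\le\min_jY_j$.

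Since $b>3$, we have $(4d-2)(b-1)>m$. Pick $s\in[1,(b-1)/2)$ such that $k=(4d-2)s$ satisfies $2k>m$. Markov's inequality under $\bbP^\omega$ bounds the probability by $Ct^{-2k}\bbQ[\prod_jY_j^s]$. Under $\trho^{\,\otimes}$ the $Y_j$ are independent, and they have finite moments of order $s$ by \eqref{eq:mom} and Minkowski's inequality. We conclude by \eqref{eq:dom}.
\end{proof}

For every configuration $\varphi$, set
\[
p_x(\varphi)=\frac1{Z_x(\varphi)}\int_0^\infty\prod_{y\sim x}e^{-U(s+\varphi_y)}\De s,\qquad\lambda_x(\varphi)=-\log(1-p_x(\varphi)),
\]
so that $p_x=\bbP[\varphi_x<0|\cF_{\{x\}^c}]$. Since $U$ is even and increasing on $[0,\infty)$,
\begin{align}
p_x(\varphi)&\geq\frac{\Psi(\max_{y\sim x}|\varphi_y|)}{\gamma Z_x(\varphi)},\label{eq:plow}\\
p_x(\varphi)&\le\frac12\wedge\frac{\Psi(\min_{y\sim x}\varphi_y)}{\gamma Z_x(\varphi)}\qquad\text{if }\min_{y\sim x}\varphi_y\geq0.\label{eq:pup}
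\end{align}

\begin{lemma}\label{lem:spike}
In case \textup{(L)}, as $t\to\infty$,
\[
\bbP[\varphi_0>t]\sim\bbE[\lambda_0(\varphi+t)]\sim\Psi(t),\qquad\bbE[p_0(\varphi+t)^2]=o(\Psi(t)).
\]
\end{lemma}
\begin{proof}
Write $p=p_0(\varphi+t)$ and $\lambda=\lambda_0(\varphi+t)$. By symmetry $\bbP[\varphi_0>t]=\bbE[p]\le\bbE[\lambda]$. By \eqref{eq:plow} and Fatou's lemma, $\bbE[p]\geq(1-o(1))\Psi(t)$.

Let $L=\{\min_{y\sim0}\varphi_y\le-\varepsilon t\}$ with $\varepsilon\in(0,1)$. By \eqref{eq:pup}, $\bbE[p;L^c]\le\Psi((1-\varepsilon)t)$, and by dominated convergence $\bbE[p^2;L^c]=o(\Psi(t))$. On $L^c$ we also have $\lambda\le p+p^2$. On the other hand, Lemma~\ref{lem:pair} gives
\[
\bbE[p;L]=\bbP[\{\varphi_0<-t\}\cap L]\le Ct^{-m-c}.
\]
Since $Z_0\le\int e^{-U}$ and $U(s)\le C\log(2+|s|)$, restricting the height at $0$ to $[0,1]$ shows that $\lambda\le CX$, where $X=\log(2+t+\max_{y\sim0}|\varphi_y|)$. Distinguishing whether $p\le1/2$ or not, we get $\lambda\le CpX$. By H\"older's inequality, for small $\delta>0$,
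\[
\bbE[\lambda;L]\le C\,\bbE[p;L]^{1-\delta}\,\bbE[X^{1/\delta}]^\delta=o(\Psi(t)).
\]
Since $\Psi((1-\varepsilon)t)/\Psi(t)\to(1-\varepsilon)^{-m}$, the lemma follows on letting $\varepsilon\to0$.
\end{proof}

\section{Decay of the probability of the hard wall event}\label{sec:wall}

\subsection{Lower bound}
We lift the field by a profile adapted to the conductances, and then remove the remaining violations of the constraint.

\begin{prop}\label{prop:lower}
In cases \textup{(P)} and \textup{(L)}, $\liminf_{N\to\infty}v_N^{-1}\log\bbP[\cW]\geq-\cI(f_V)$.
\end{prop}
\begin{proof}
Write $h=h_N$. Take $f$ as in \eqref{eq:smooth} and a small $\varepsilon>0$, and let $F_N$ and $\cG_N$ be given by Lemma~\ref{lem:hom}, b). It suffices to show that
\begin{equation}\label{eq:goal}
-\log\bbP[\cW]\le v_N\Big(\frac{\ah+\varepsilon}2\int|\nabla f|^2+\int_V\Theta(f)+o(1)\Big).
\end{equation}

\emph{Case} (P). On $\cG_N$ we have $hF_N\geq t:=(1+\varepsilon)h$ on $V_N$. Apply \eqref{eq:sidak}, and then Jensen's inequality under $\bbQ[\,\cdot\,|\cG_N]$. This gives
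\[
-\log\bbP[\cW]\le o(1)+(1+o(1))\Big(\frac{h^2}2\bbQ[\cE^\omega(F_N)]+|V_N|\,\bbQ\big[-\log\bbP^\omega[|\varphi_0|\le t]\big]\Big).
\]
For $t\geq1$,
\[
-\log\bbP^\omega[|\varphi_0|\le t]\le Ce^{-t^2/(2g^\omega(0,0))}\log(2+g^\omega(0,0)),
\]
and the last factor has all moments. By H\"older's inequality, Lemma~\ref{lem:tailP} and \eqref{eq:hP}, the mean of the right-hand side is at most $N^{-2(1+\varepsilon)^\alpha+o(1)}$. Its contribution is thus $o(N^{d-2})$, and \eqref{eq:goal} follows.

\emph{Case} (L). Let $(\omega,\varphi)$ have law $\bbP[\,\cdot\,|\cG_N]$ and set $\varphi^{(0)}=\varphi+hF_N$. By the Cameron--Martin formula, the law of $\varphi^{(0)}$ has entropy at most
\[
H_0=-\log\bbQ[\cG_N]+\tfrac12h^2\,\bbQ[\cE^\omega(F_N)|\cG_N].
\]
Let $\Lambda_0$ be the set of even sites of $V_N\cup\partial V_N$, and $\Lambda_1$ the set of odd sites of $V_N$. Obtain $\varphi^{(1)}$ from $\varphi^{(0)}$ by resampling the heights in $\Lambda_0$, conditioned to be non-negative. Obtain $\varphi^{(2)}$ from $\varphi^{(1)}$ by doing the same in $\Lambda_1$. Then $\varphi^{(2)}\in\cW$. Heights at sites of equal parity are conditionally independent, so \eqref{eq:chain2} yields
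\begin{equation}\label{eq:twosteps}
-\log\bbP[\cW]\le H_0+\sum_{x\in\Lambda_0}E[\lambda_x(\varphi^{(0)})]+\sum_{x\in\Lambda_1}E[\lambda_x(\varphi^{(1)})].
\end{equation}

Fix $x\in\Lambda_0\cup\Lambda_1$ and let $t_x=hf(x/N)\geq ch$. All the estimates below are uniform in $x$. On $B(x,2)$ we have $\varphi^{(0)}=\varphi+t_x+o(1)$, since $h(\log N)^2/N\to0$. The potential $U$ is uniformly continuous, because $U(s+1)-U(s)\to0$. Hence, for $y=x$ and for $y\sim x$, the single-site Gibbs densities at $y$ with boundary conditions $\varphi^{(0)}$ and $\varphi+t_x$ agree up to a uniform factor $1+o(1)$. The same is then true of $p_y$ and $1-p_y$, and therefore of $\lambda_y$. By Lemma~\ref{lem:spike}, for every $\delta>0$,
\begin{equation}\label{eq:step0}
E[\lambda_x(\varphi^{(0)})]\le(1+o(1))\Psi(t_x),\qquad P\Big[\max_{y\sim x}p_y(\varphi^{(0)})>\delta\Big]=o(\Psi(t_x)).
\end{equation}

Now let $x\in\Lambda_1$. All its neighbors are in $\Lambda_0$, so $\lambda_x(\varphi^{(1)})\le\log2$ by \eqref{eq:pup}. The event in \eqref{eq:step0} thus contributes $o(\Psi(t_x))$ to $E[\lambda_x(\varphi^{(1)})]$. Off this event, the conditional density of $(\varphi^{(1)}_y)_{y\sim x}$ given $(\omega,\varphi)$ is at most $(1+o(1))(1-\delta)^{-2d}$ times the Gibbs density on these sites with boundary condition $\varphi+t_x$. By the Gibbs property of $\bbP$,
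\[
E[\lambda_x(\varphi^{(1)})]\le(1+o(1))(1-\delta)^{-2d}\,\bbE[\lambda_x(\varphi+t_x)]+o(\Psi(t_x)).
\]
As $\delta$ is arbitrary, the two sums in \eqref{eq:twosteps} add up to at most
\[
(1+o(1))\sum_{x\in\Lambda_0\cup\Lambda_1}\Psi(t_x)=(1+o(1))\,N^d\Psi(h)\int_Vf^{-m}.
\]
Since $N^d\Psi(h)=v_N$ by \eqref{eq:hL}, this proves \eqref{eq:goal}.
\end{proof}

\subsection{Upper bound}
Let $\nu_N=\bbP[\,\cdot\,|\cW]$. By Proposition~\ref{prop:lower}, $H(\nu_N|\bbP)=-\log\bbP[\cW]=O(v_N)$. Hence Proposition~\ref{prop:macro} applies, and $\varphi^N$ is tight under $\nu_N$.

\begin{prop}\label{prop:upper}
Suppose that, along a subsequence, $\varphi^N$ converges in law to $f$ under $\nu_N$. Then, along that subsequence,
\[
\limsup_Nv_N^{-1}\log\bbP[\cW]\le-E[\cI(f)].
\]
\end{prop}
\begin{proof}
We pass to a further subsequence realizing the upper limit, and by Skorokhod's theorem we assume that the convergence is almost sure. The limit $f$ is finite almost everywhere and non-negative on $V$. For each fixed $y\in\Z^d$, the translates $\varphi^N(\cdot+y/N)$ also converge to $f$, locally in measure.

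\emph{Case} (P). By Proposition~\ref{prop:macro}, we only need to show that $f\geq1$ almost everywhere on $V$. Fix $\varepsilon\in(0,1)$ and take $r,\delta,c$ from Lemma~\ref{lem:box}. Call $x\in V_N\cap(2r+2)\Z^d$ \emph{low} if there is $s\le(1-\varepsilon)h_N$ such that $|\varphi_y-s|\le\delta h_N$ on $\partial B(x,r)$. Let $n_N$ be the number of low sites. Given the field outside the union of the boxes $B(x,r)$, the boxes are independent under $\bbP$. By Lemma~\ref{lem:box} with $t=h_N$, each low site is negative with conditional probability at least $N^{-2+2c}$. Thus \eqref{eq:chain1} gives
\[
\nu_N[n_N]\le N^{2-2c}H(\nu_N|\bbP)=o(N^d).
\]
On the other hand, by convergence in measure,
\[
\liminf_NN^{-d}n_N\geq(2r+2)^{-d}\,|\{z\in V:f(z)<1-\varepsilon\}|.
\]
By Fatou's lemma this set is almost surely null. Let $\varepsilon\to0$.

\emph{Case} (L). Now let $\Lambda_0$ and $\Lambda_1$ be the sets of even and odd sites of $V_N$. Let $\varphi^{(0)}\sim\nu_N$. Obtain $\varphi^{(1)}$ by resampling the heights in $\Lambda_0$, and then $\varphi^{(2)}$ by resampling those in $\Lambda_1$, this time \emph{without} conditioning. Let $\nu_N^{(j)}$ be the law of $\varphi^{(j)}$. The field $\varphi^{(0)}$ is non-negative on $\Lambda_0$, and $\varphi^{(1)}$ is still non-negative on $\Lambda_1$. Two applications of \eqref{eq:chain1}, and $\lambda_x\geq p_x$, give
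\begin{equation}\label{eq:add}
H(\nu_N|\bbP)\geq H(\nu_N^{(2)}|\bbP)+\sum_{j=0,1}\sum_{x\in\Lambda_j}E[p_x(\varphi^{(j)})].
\end{equation}
All three laws have entropy $O(v_N)$. By Proposition~\ref{prop:macro} we may assume that the three rescaled fields converge jointly, and almost surely. Two consecutive fields agree on the cells of one parity, and the indicator of these cells converges weakly to $1/2$. So the three limits coincide with $f$, and
\begin{equation}\label{eq:elastic}
\liminf_Nv_N^{-1}H(\nu_N^{(2)}|\bbP)\geq\frac{\ah}2\,E\int|\nabla f|^2 .
\end{equation}

Let $K>0$, and let $A$ be a bounded Lipschitz function of finitely many gradients with $0\le A\le1/Z_0$. By \eqref{eq:plow} and $v_N=N^d\Psi(h_N)$,
\[
\frac1{v_N}\sum_{x\in\Lambda_j}p_x(\varphi^{(j)})\geq\frac1{\gamma N^d}\sum_{x\in\Lambda_j}A(\varphi^{(j)}_{x+\cdot})\bigg(K\wedge\frac{\Psi(\max_{y\sim x}|\varphi^{(j)}_y|)}{\Psi(h_N)}\bigg).
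\]
View the summands as functions of $z$ through $x=\lfloor Nz\rfloor$. The factor in parentheses is bounded and converges in measure on $V$ to $K\wedge\Theta(f)$. By Proposition~\ref{prop:local}, the bounded weights $A(\varphi^{(j)}_{x+\cdot})\mathbf 1_{\Lambda_j}(x)$ converge weakly on $V$, in probability, to $\bbE[A]/2$. Therefore
\[
\liminf_N\frac1{v_N}\sum_{j=0,1}\sum_{x\in\Lambda_j}E[p_x(\varphi^{(j)})]\geq\frac{\bbE[A]}\gamma\,E\int_VK\wedge\Theta(f).
\]
Since $1/Z_0$ is continuous, we can let $A\uparrow1/Z_0$ and $K\uparrow\infty$. Together with \eqref{eq:add} and \eqref{eq:elastic}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, i)]
Every subsequence has a further subsequence to which Proposition~\ref{prop:upper} applies, and $E[\cI(f)]\geq\cI(f_V)$. This matches Proposition~\ref{prop:lower}.
\end{proof}

\section{Entropic repulsion: Shape and local behavior}\label{sec:rep}

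We now complete the proof of the main theorem, and then discuss its scope.

\begin{proof}[Proof of Theorem~\ref{thm:main}, ii) and iii)]
Let $f$ be a subsequential limit of $\varphi^N$ under $\bbP[\,\cdot\,|\cW]$. By Propositions~\ref{prop:lower} and~\ref{prop:upper}, $E[\cI(f)]\le\cI(f_V)$. The minimizer is unique, so $f=f_V$ almost surely. By tightness, $\varphi^N\to f_V$ in $\cX$ in probability. As $f_V$ is continuous, this is ii). Part iii) follows from Proposition~\ref{prop:local}, because the conditioned law has entropy $O(v_N)=o(N^d)$.
\end{proof}

\begin{remark}
\begin{enumerate}
\item In case (P) we also obtain the leading order of the maximum of the unconditioned field:
\[
h_N^{-1}\max_{x\in V_N}\varphi_x\longrightarrow(d/2)^{1/\alpha}\quad\text{in $\bbP$-probability.}
\]
Indeed, $t=(d/2)^{1/\alpha}h_N$ satisfies $\capa U(t)\sim d\log N$. The upper bound follows from Lemma~\ref{lem:tailP} and a union bound. For the lower bound, by Markov's inequality, with probability tending to one at least half of the boxes used in Proposition~\ref{prop:upper} have boundary values in $[-\delta t,\delta t]$. By Lemma~\ref{lem:box}, their centers fall below $-(1-\varepsilon)t$ conditionally independently, each with probability at least $N^{-d+c}$. We conclude by symmetry.

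\item Suppose that $\bbP\neq\bbP^\w$. In case (P) our theorem describes the free state, but we do not determine the rate under $\bbP^\w$. To do so one would have to decide whether, under $\bbP^\w$, a macroscopic region can be turned into a softer phase at a cost $O(v_N)$. For the model of \cite{BK}, uniqueness holds for almost all values of the parameters \cite{Bu}.

\item The second moment condition in \eqref{eq:mix} is what excludes macroscopic jumps of the interface in Lemma~\ref{lem:surface}. We do not claim that the resulting restriction $b>3$ is optimal. Potentials whose growth lies between (P) and (L), and potentials that are not Gaussian mixtures, are not treated here.
\end{enumerate}
\end{remark}

\appendix

\section{Proof of Proposition~\ref{prop:states}}\label{app:states}

\emph{Free and wired resistances.} This step is the usual amenability argument, see \cite[Chapter 10]{LP}. Let $\omega$ have law $\bbQ$ or $\bbQ^\w$. Let $R_e^{\mathrm f}\geq R_e$ be the free and the wired effective resistance across $e$ in the infinite network, so that $R_e$ is the variance of $\nabla_e\varphi$ under $\bbP^\omega$. In a finite connected network, the sum over the edges of conductance times effective resistance equals the number of vertices minus one. Apply this to large free and wired cubes, and use Rayleigh's principle and the invariance of the law. We get $E[\omega_eR_e^{\mathrm f}]\le1/d\le E[\omega_eR_e]$. Hence
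\begin{equation}\label{eq:foster}
R_e^{\mathrm f}=R_e\ \text{ almost surely},\qquad E[\omega_eR_e]=1/d .
\end{equation}
The free and wired covariances of the gradients are ordered as quadratic forms and have the same diagonal, so they coincide.

\emph{Convergence.} Couple the laws $\bbQ_\Lambda$, along an increasing sequence of cubes, so that the conductances increase to a sample of $\bbQ$. The conditional variance of any finite linear combination of gradients is monotone in $\Lambda$ and in the conductances, and for fixed $\Lambda$ it is continuous in the latter. Exchanging the two monotone limits shows that it converges to its free value in the limiting network, which is its value under $\bbP^\omega$. The wired case is the same with the inequalities reversed, and there the argument applies to the heights as well. By monotonicity, the convergence holds along any sequence of cubes that eventually contains every finite set.

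\emph{Gibbs property.} The Gibbs kernels of \eqref{eq:formal} are weakly continuous in the boundary condition, so the limits are Gibbs measures for the field modulo constants. By \eqref{eq:flow}, the average of $\varphi$ over $B(0,2^k)$ has second moment at most $C2^{k(2-d)}$, and so it tends to $0$ almost surely. Thus $\varphi$ is recovered from its gradients by a rule that commutes with finitely supported changes of the field. The Gibbs property for the heights follows. By weak continuity again, the conditional law of $\omega_e$ given $\nabla_e\varphi=s$ remains $e^{U(s)-\omega s^2/2}\rho(\De\omega)$ in the limit.

\emph{Mixing.} Let $A,A'$ be non-negative, bounded, continuous and decreasing local functions of $\omega$, and let $A'_x$ be the translate of $A'$ by $x$. For $n$ large and then $|x|$ large, the FKG inequality and \eqref{eq:block} give
\[
\bbQ[A]\,\bbQ[A']\le\bbQ[AA'_x]\le\bbQ_{B(0,n)}[A]\,\bbQ_{B(0,n)}[A'].
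\]
Let $|x|\to\infty$ and then $n\to\infty$. Such functions span a dense subspace of $L^2(\bbQ)$, so $\bbQ$ is mixing.

\emph{Proof of \eqref{eq:crit}.} Let $W(s)=sU'(s)$. By \eqref{eq:mix}, the conditional mean of $\omega_e(\nabla_e\varphi)^2$ given $\nabla_e\varphi=s$ is $W(s)$. With $G$ an independent standard Gaussian, \eqref{eq:foster} therefore reads
\[
E\big[W(\sqrt{R_e}\,|G|)\big]=1/d
\]
under both $\bbQ$ and $\bbQ^\w$. In a monotone coupling $\omega\le\omega^\w$ we have $R_e(\omega)\geq R_e(\omega^\w)$. If $W$ is strictly increasing, these resistances must be almost surely equal. Then \eqref{eq:foster} gives $E[(\omega_e^\w-\omega_e)R_e]=0$, so that $\omega=\omega^\w$.\qed

\section{Proof of Lemma~\ref{lem:hom}}\label{app:hom}

The Cauchy--Schwarz inequality gives $\ah\geq1/\trho[\omega^{-1}]>0$. Choose $K$ with $\rho[\omega>K]<1/(2d)$. By \eqref{eq:dom}, the clusters of edges with $\omega_e>K$ have diameters with exponential tails. Let $y(x)$ be the lexicographically smallest site in the cluster of $x$. Then $y(x)-x$ is stationary with exponential tails, and $\nabla_ey=0$ whenever $\omega_e>K$. So $\nabla(p\cdot y)$ is admissible in \eqref{eq:ah}, and $\ah<\infty$. The admissible fields form a closed affine subspace of $\cH$, so the minimum is attained at a field that is linear in $p$.

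\emph{Proof of} a). By symmetry the expectation is a multiple of $|p|^2$, so we may fix a unit vector $p$. We first work under $\bbQ$. Let $u^z$ be an optimizer for $J_{z+\square_\ell}(p)$, and define the covariant field
\[
\zeta_e^\ell=\ell^{-d}\sum_{z:\,e\subseteq z+\square_\ell}\nabla_eu^z .
\]
The energy of $u^z$ in its cube is $2J_{z+\square_\ell}(p)$, whose mean is at most $C\ell^d$. By Jensen's inequality and stationarity, $\|\zeta^\ell\|\le C$ and
\[
\sum_ip_i\,\bbQ[\zeta^\ell_{0,e_i}]-\tfrac12\|\zeta^\ell\|^2\geq\ell^{-d}\,\bbQ[J_{\square_\ell}(p)].
\]
Only cubes that contain some but not all the edges of a plaquette contribute to the circulation of $\zeta^\ell$ around it. The edges involved lie on the boundary of these cubes. By stationarity and the Cauchy--Schwarz inequality, the circulation has $L^1$-norm at most $C\ell^{-d}\ell^{d/2}\ell^{(d-1)/2}=C\ell^{-1/2}$. So every weak limit of $\zeta^\ell$ in $\cH$ is a gradient. By weak lower semicontinuity of the norm and \eqref{eq:ah},
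\[
\limsup_{\ell\to\infty}\ell^{-d}\,\bbQ[J_{\square_\ell}(p)]\le\sup_{p'\in\R^d}\Big(p\cdot p'-\frac{\ah}2|p'|^2\Big)=\frac1{2\ah}.
\]

To pass to the finite-volume law, pack $\square_L$ with cubes of side $\ell$. Then $J_{\square_L}(p)$ is at most the sum of $J_\square(p)$ over these cubes, plus the sum of $p_e^2/(2\omega_e)$ over the remaining edges. For a cube $\square$ far from the boundary of $\square_L$, the mean $\bbQ_{\square_L}[J_\square(p)]$ is close to $\bbQ[J_\square(p)]$, by the monotone coupling and dominated convergence. Hence
\[
\limsup_{L\to\infty}L^{-d}\,\bbQ_{\square_L}[J_{\square_L}(p)]\le\ell^{-d}\,\bbQ[J_{\square_\ell}(p)]+C/\ell,
\]
and a) follows on letting $\ell\to\infty$.

\emph{Proof of} b). Let $\zeta^k$ be the minimizer in \eqref{eq:ah} for $p=e_k$. By polarization, the Gram matrix of $\zeta^1,\dots,\zeta^d$ in $\cH$ is $\ah\,\mathrm{Id}$. Let $v$ be a primitive of the centered field $\zeta^k-\nabla y_k$. Since $\bbQ$ is mixing, the ergodic theorem along the coordinate directions gives
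\begin{equation}\label{eq:sublin}
\bbQ\big[|v(z)-v(0)|\big]=o(|z|).
\end{equation}
Let $\chi^z(x)$ be $v(x)-v(z)$ truncated at the levels $\pm(L-|y(x)-z|_\infty)_+$, and set
\[
\chi_L(x)=(2L-1)^{-d}\sum_{z\in\Z^d}\chi^z(x).
\]
This field is covariant and bounded by $L$. For a fixed edge $e$, at most $2(2L-1)^d$ of the terms $\nabla_e\chi^z$ are non-zero, and each is bounded by $|\nabla_ev|+|\nabla_ey|$. By \eqref{eq:sublin}, the proportion of these $z$ for which the truncation is active at an endpoint of $e$ tends to $0$ in probability as $L\to\infty$. By dominated convergence, $\nabla\chi_L\to\nabla v$ in $\cH$.

Doing this for each $k$, we find a bounded covariant $\R^d$-valued field $\chi$ such that $\Phi=y+\chi$ satisfies $\|\nabla(p\cdot\Phi)\|^2\le(\ah+\varepsilon)|p|^2$ for all $p$. Set $F_N(x)=f(\Phi(x)/N)$. Since $\Phi(x)-x$ is stationary with exponential tails, $F_N$ is almost surely finitely supported and $\bbQ[\cG_N]\to1$. By stationarity,
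\[
\bbQ[\cE^\omega(F_N)]=\sum_{i=1}^d\bbQ\bigg[\omega_{0,e_i}\sum_{x\in\Z^d}\Big(f\Big(\frac{x+\Phi(e_i)}N\Big)-f\Big(\frac{x+\Phi(0)}N\Big)\Big)^2\bigg].
\]
After division by $N^{d-2}$, the inner sum is bounded by $C|\Phi(e_i)-\Phi(0)|^2$ and converges to $\int(\nabla f\cdot(\Phi(e_i)-\Phi(0)))^2$. Dominated convergence proves b).\qed

\end{document}
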